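\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ran}{\mathbb R_{\mathrm{an}}}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathbb H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fw}{\mathfrak w}
\newcommand{\eps}{\varepsilon}

\title{O-minimality of analytic gradient trajectories and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is one o-minimal expansion of the real field that defines every relatively compact trajectory of every real analytic gradient vector field, in every dimension and for every analytic Riemannian metric. This strengthens the recently established non-oscillation of such trajectories. The structure is exponentially bounded, so it satisfies an exponential {\L}ojasiewicz inequality, and it defines all subgradient curves of its own locally Lipschitz functions. The main tool is a curve selection theorem for arbitrary sets: every sequence has a subsequence on a curve whose jets do not oscillate with respect to a given countable family of subanalytic sets.
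\end{abstract}
\maketitle

\section{Introduction}

The {\L}ojasiewicz inequality compares two continuous functions on a compact set when the zeros of one are zeros of the other. It needs the data to be tame. Basu and Mohammad-Nezhad \cite{BM} bounded its exponent for semi-algebraic data, proved a uniform version in polynomially bounded o-minimal structures, and applied their bound to descent methods.

Applications to descent go back to the theorem of {\L}ojasiewicz \cite{Loj} that a relatively compact solution of
\begin{equation}\label{eq:grad}
\dot x=-\nabla f(x)
\end{equation}
has finite length if $f$ is analytic. The solution is usually not subanalytic, so the geometry that controls $f$ says nothing directly about it. Thom's gradient conjecture and the non-oscillation conjecture each assert that the solution nevertheless has one particular property of a tame curve.

The question behind these conjectures is whether the solution \emph{is} a tame curve, that is, whether it is definable in an o-minimal structure. We prove that it is.

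\section{Main results}

We refer to \cite{vdD98} for o-minimal structures. As usual, $\Ran$ is the real field with all restricted analytic functions, and $\exp_N$ is the $N$-fold iterate of $\exp$.

\subsection{Analytic case}

\begin{theorem}\label{thm:an}
There is an o-minimal expansion $\G$ of $\R_{\mathrm{an},\exp}$ with the following property. Let $U\subset\R^n$ be open, with an analytic Riemannian metric, and let $f:U\to\R$ be analytic. Every solution $x:J\to U$ of \eqref{eq:grad} on an interval $J$, whose image is relatively compact in $U$, is definable in $\G$ as a function of time.
\end{theorem}

By taking a chart, the theorem applies to the germ of any convergent gradient trajectory on an analytic Riemannian manifold.

\begin{corollary}\label{cor:types}
Let $x_1,\dots,x_k$ be trajectories as in Theorem~\ref{thm:an}, possibly of different functions, and let $S$ be globally subanalytic. The sets
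\[
\{(t_1,\dots,t_k)\mid (u,t_1,x_1(t_1),\dots,t_k,x_k(t_k))\in S\},\qquad u\in\R^p,
\]
have finite Betti numbers and fall into finitely many homeomorphism types.
\end{corollary}

\begin{remark}[Comparison with non-oscillation]
Non-oscillation follows from the case $k=1$, $p=0$. It does not imply definability. Rolin, Sanz and Sch\"afke \cite{RSS} found a non-oscillating trajectory of an analytic vector field that is definable in no o-minimal structure. They also found trajectories that are definable separately but not together.
\end{remark}

\subsection{O-minimal case}
We write $\partial f$ for the Clarke subdifferential.

\begin{theorem}\label{thm:closed}
There is an o-minimal expansion $\G$ of $\R_{\mathrm{an},\exp}$ with the following properties.
\begin{enumerate}
\item Every definable function $\R\to\R$ is eventually bounded by some $\exp_N$.
\item Let $f$ be definable and locally Lipschitz on an open set $U\subset\R^n$. Let $R$ be a definable, locally Lipschitz field of positive definite symmetric matrices on $U$. Let $x:J\to U$ be locally absolutely continuous on an interval $J$, with
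\[
\dot x\in -R(x)\,\partial f(x)\quad\text{almost everywhere}.
\]
If $R$ is the identity, or if $x(J)$ is relatively compact in $U$, then $x$ is definable.
\end{enumerate}
\end{theorem}

\begin{corollary}[{\L}ojasiewicz inequality]\label{cor:loj}
Let $F,G$ be continuous functions on a compact set, definable in $\G$, with $F^{-1}(0)\subset G^{-1}(0)$. There are $N$ and $c>0$ such that $|F|\ge c/\exp_N(1/|G|)$ wherever $G\neq0$.
\end{corollary}

\begin{remark}[Exponentials are needed]
For $f=x^4/4+y^2/2$, a trajectory lies on $y=e^{-1/(2x^2)}$. No power inequality bounds $|x|$ by $|y|$ on it.
\end{remark}

\subsection{Curve selection in Hardy fields}
A \emph{Hardy field} is a field of germs at $+\infty$ of real functions that is closed under differentiation. The variable is denoted by $t$.

\begin{definition}
Let $\LL$ be the language of ordered rings with countably many restricted analytic functions, and let $T$ be the theory of $\R$ in $\LL$. We call $\LL$ \emph{admissible} if every function definable without parameters is piecewise given by terms in $\LL$, inverses and roots. A \emph{$T$-Hardy field} is a Hardy field closed under all such functions.
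\end{definition}

By \cite[Corollary 2.15]{DMM} and a countable closure argument, every countable set of restricted analytic functions lies in an admissible language.

\begin{theorem}\label{thm:env}
Let $\LL$ be admissible and let $H$ be a countable $T$-Hardy field. Let $\eta:[t_0,\infty)\to[-\infty,\infty)$ be upper semicontinuous and finite at arbitrarily large $t$. Then some $T$-Hardy field containing $H$ has an element $y$ such that $y(t)\ge\eta(t)$ for all large $t$, with equality at arbitrarily large $t$.
\end{theorem}

If $\eta=-\infty$ outside a sequence $t_i\to\infty$, this says that $y$ takes arbitrary prescribed values along a subsequence.

\subsection{Outline of the proofs}
The structure $\G$ consists of the sets around which no curve from a $T$-Hardy field oscillates. Of the axioms of an o-minimal structure, only closure under projection is not immediate, and it follows from Theorem~\ref{thm:env}.

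To put a trajectory in $\G$, we must show that it coincides with every Hardy curve that it meets at arbitrarily large times. We divide their difference by a majorant from Theorem~\ref{thm:env}. The quotient is a bounded solution of a time-dependent gradient system, and we show that it has finite length. It therefore cannot travel infinitely often between the origin and the unit sphere.

Most of the work is in Theorem~\ref{thm:env}. The function $\eta$ determines a gap in a large $T$-Hardy field. We show that a function can be steered across this gap and back without changing the definable conditions on its jet. We then steer it down, infinitely often, until it first touches $\eta$.

Section~\ref{sec:prior} reviews earlier work and Section~\ref{sec:hardy} collects the facts we use. The proofs are in Section~\ref{sec:proofs}, applications in Section~\ref{sec:app}, and open problems in Section~\ref{sec:concl}.

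\section{Prior and related work}\label{sec:prior}

\subsection{Gradient trajectories}
Kurdyka \cite{Kur} extended the finite length theorem to o-minimal structures. Kurdyka, Mostowski and Parusi\'nski \cite{KMP} proved Thom's conjecture, and Do, Jentzen and Kuckuck \cite{DJK} extended it to all definable potentials. Recent preprints prove non-oscillation for analytic potentials \cite{NO1} and for definable potentials \cite{NO2}. These are the closest earlier results, and we do not use them.

In the plane, non-oscillating trajectories are Rolle leaves, so they are definable by Speissegger's theorem \cite{Spe}. In higher dimension, o-minimality is known for trajectories satisfying quasi-analyticity conditions \cite{RSS} and for interlaced trajectories in dimension three \cite{LSS}. Theorem~\ref{thm:an} makes no assumption on the dimension or the critical set.

\subsection{Sources of the methods}
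We rely on the theory of maximal Hardy fields of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH,ADHmax}. That theory concerns differential polynomials; Proposition~\ref{prop:generic} makes the passage to subanalytic equations. Its fixed point argument follows the use of split linear operators in \cite{vdH,ADHmax}.

Slowly varying cut-offs and iterated logarithmic derivatives are used to fill gaps in \cite{ADHgap}, following Sj\"odin. We adapt them to obtain exact contact with a given function. Proposition~\ref{prop:length} develops the idea of selecting one extremal point on each level set \cite{Kur,DD}. The perturbation by $\sin t$ in Proposition~\ref{prop:structure} is due to Boshernitzan \cite{Bos}.

\section{Hardy fields and their gaps}\label{sec:hardy}

Fix an admissible $\LL$. We write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, and $f\asymp g$ for $f\preceq g\preceq f$. In a Hardy field l'H\^opital's rule holds in both directions. A bounded germ $g$ has integrable derivative, so
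\begin{equation}\label{eq:H}
g\preceq1,\quad h\to+\infty\quad\Longrightarrow\quad g'\prec h'.
\end{equation}
Applying this to small powers of $|g|$ gives $g^{(k)}\preceq|g|^{1/2}$ when $g\prec1$. A Hardy field is \emph{Liouville closed} if it is real closed and closed under $\exp$ and integration.

\subsection{Extensions}
A $T$-Hardy field $K$ is a model of $T$, and a formula holds for $q\in K^n$ if and only if it holds for $q(t)$ for all large $t$ \cite[\S5]{DMM}. We view $K$-definable sets also as sets depending on $t$. A $K$-definable function that is continuous for each large $t$ is jointly continuous for large $t$ \cite[Chapter 6]{vdD98}.

A family $x$ of germs \emph{determines a type} over $K$ if it is eventually inside or eventually outside each $K$-definable set. The values at $x$ of $K$-definable functions then form an elementary extension $K\langle x\rangle$. By $C^1$ cell decomposition, this is a $T$-Hardy field if the members of $x$ are $C^1$ and their derivatives lie in $K\langle x\rangle$. A single germ in an ordinary Hardy field extension of $K$ determines a type, by o-minimality. In particular we can adjoin real numbers, exponentials and integrals.

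\begin{fact}[{\cite[\S5]{vdD97}, \cite[\S9]{DS}}]\label{fact:val}
Let $K\models T$ and let $x$ lie in an elementary extension. If each $x-g$, $g\in K$, is $\asymp$ an element of $K$, then so is every element of $K\langle x\rangle$. If $x>0$ is not $\asymp$ an element of $K$, then every element of $K\langle x\rangle$ is $\asymp gx^q$ for some $g\in K$, $q\in\mathbb Q$.
\end{fact}

Call positive germs $u_n$ \emph{independent} over $K$ if $g\prod u_n^{k_n}$ tends to $0$ or $\infty$ for all $g\in K^{>0}$ and all nonzero, finitely supported integer vectors $(k_n)$. By Fact~\ref{fact:val} and induction, independent germs determine a type, and none is definable over $K$ and its predecessors.

\begin{fact}\label{fact:growth}
\textup{(a)} Every element of a differentially algebraic Hardy field extension of a Hardy field $K$ is bounded by $\exp_N(g)$ for some $g\in K(t)$ \textup{(}see \cite[\S5]{ADHom}\textup{)}.

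\textup{(b)} If $K\supset\R$ is Liouville closed of countable cofinality and $\phi$ is continuous, then some Hardy field extension contains a germ $y>K$ with $y>\phi$ eventually \cite[Theorem 5.1]{ADHgap}.
\end{fact}

\begin{lemma}\label{lem:large}
Let $K\supset\R$ be a Liouville closed $T$-Hardy field, and let $y>K$ lie in a Hardy field extension. Then $y$ and its derivatives generate a $T$-Hardy field over $K$ in which the powers of $y$ are cofinal. No jet of $y$ lies in a $K$-definable set with empty interior.
\end{lemma}

\begin{proof}
Put $y_0=y$ and $y_{n+1}=y_n'/y_n$. Each $y_n$ exceeds $K$, since $K$ is Liouville closed. By \eqref{eq:H}, $y_{n+1}^N\prec y_n$ for all $N$. So the $y_n$ are independent over $K$, and $y_n'=y_ny_{n+1}$.
\end{proof}

Call a $T$-Hardy field $K\supset\R$ \emph{full} if it is Liouville closed and is cofinal in no proper $T$-Hardy field extension.

\begin{lemma}\label{lem:full}
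Every $T$-Hardy field $H$ of countable cofinality lies in a full one of countable cofinality.
\end{lemma}

\begin{proof}
Take $K\supset H$ maximal among the $T$-Hardy fields whose elements are bounded by germs $\exp_N(|h|+t)$, $h\in H$. By Fact~\ref{fact:val}, $K(x)$ is cofinal in $K\langle x\rangle$. So by Fact~\ref{fact:growth}(a), adjoining a real number, an exponential or an integral preserves these bounds.
\end{proof}

\subsection{Gaps}
Let $K\supset\R$ be Liouville closed. A \emph{gap} is a partition $K=A\cup B$ with $A<B$, both nonempty, such that $A$ has no maximum and $B$ no minimum. Let $\hat z$ realize it in an ordered field extension. The gap is \emph{immediate} if for each $g\in K$ there is $\tilde g\in K$ with $\hat z-\tilde g\prec\hat z-g$.

Otherwise there is a best approximation $f\in K$. Since $K\supset\R$, the difference $\hat z-f$ is not $\asymp$ any element of $K$. We then call the gap an \emph{edge}, with data
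\[
f,\qquad \eps=\operatorname{sign}(\hat z-f),\qquad V=\{g\in K\mid g\prec \hat z-f\}.
\]
Here $V$ is a convex subgroup, different from $0$ and from $K$.

\begin{lemma}\label{lem:int}
The \emph{integrability gap}, given by $A=\{g\mid e^g\text{ is integrable}\}$, is immediate.
\end{lemma}

\begin{proof}
Given $f\in K$, there is $h\to+\infty$ in $K$ with $e^f=h'$ or $e^f=h'/h^2$. Then $g=\log(h'/h)\in B$ and $g-2\log\log h\in A$, while $f=g\pm\log h$. So $\hat z-g\prec\hat z-f$.
\end{proof}

Put $\omega(z)=-2z'-z^2$ and $\sigma(\gamma)=\omega(-\gamma'/\gamma)+\gamma^2$. Let $\Gamma(K)$ be the set of positive non-integrable elements of $K$. Maximal Hardy fields are $\omega$-free and newtonian \cite{ADHmax}. We use these notions only through the following consequences.

\begin{fact}\label{fact:adh}
Let $K\supset\R$ be Liouville closed, and let $M\supset K$ be a maximal Hardy field in the ordinary sense.
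\begin{enumerate}
\item[(a)] Monic linear differential operators over $M$ are products of monic first order operators over $M[i]$ \cite[Introduction]{ADHmax}.
\item[(b)] We have $M=\omega(M)\cup\sigma(\Gamma(M))$, and $\sigma$ is strictly increasing on $\Gamma(M)$. The field $K$ is $\omega$-free unless some $f\in K$ satisfies $\omega(K)<f<\sigma(\Gamma(K))$ \cite[\S11.8 and 14.2.20]{ADH}.
\item[(c)] Let $K$ be $\omega$-free, and let $\hat z$ realize an immediate gap. Let $P\ne0$ be a differential polynomial over $K$ of order at most $r$, such that $P(a+\fm Y)$ has positive Newton degree whenever $a,\fm\in K$ and $\hat z-a\prec\fm$. Then some $y\in M$ realizes the gap and satisfies a nontrivial algebraic differential equation of order at most $r$ over $K$.
\end{enumerate}
\end{fact}

For (c), \cite[11.4.8]{ADH} gives such an element in an immediate differentially algebraic extension. This extension lies in a newtonization of $K$, which embeds over $K$ into $M$ \cite[\S14.5]{ADH}. A differential polynomial has positive Newton degree if, for every $\ell\to+\infty$ in $K$, its constant term does not strictly dominate its other coefficients when it is written in terms of $d/d\ell$.

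\section{Proofs of the main results}\label{sec:proofs}

\subsection{Immediate gaps}
Fix an immediate gap $\hat z$ in a Liouville closed $T$-Hardy field $K\supset\R$. In this subsection vectors carry the maximum norm.

A \emph{frame} is a triple $(a,\fm,\ell)$ in $K$ with $\fm>0$, $\hat z-a\prec\fm$ and $\ell\to+\infty$. It gives triangular affine coordinates
\[
Z_j=\Big(\frac{d}{d\ell}\Big)^j\,\frac{y-a}{\fm}
\]
on the space $K^r$ of jets $\mathbf y=(y,\dots,y^{(r-1)})$. Its \emph{box} is $\{|Z|\le1\}$.

A frame $(\tilde a,\fm\fn,\tilde\ell)$ \emph{refines} this one if $\fn\prec1$ and $\tilde\ell\preceq\ell$. Any two frames have a common refinement. For a refinement, $\ell^{-2}\prec d\tilde\ell/d\ell\preceq1$, and the chain rule gives
\begin{equation}\label{eq:refine}
Z=b+\Lambda\tilde Z,\qquad b\prec1,\quad \Lambda\preceq\fn^{1/2},\quad \Lambda_{jj}\succeq\fn\ell^{-2j},
\end{equation}
with $\Lambda$ lower triangular.

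The gap is \emph{$r$-generic} if every definable subset of $K^r$ contains or misses some box. It is \emph{generic} if this holds for all $r$. It is always $1$-generic, since no element of $K$ lies in all boxes.

We need a doubling inequality. For an $\Ran$-definable family of holomorphic functions $F$ on $\{|Z|<1\}\subset\mathbb C^r$, there are $C,p$ such that
\begin{equation}\label{eq:double}
\sup_{|Z|\le1/4}|F|\le C\rho^{-p}\sup\{|F(u)|\mid u\in\R^r,\ |u-b|\le\rho\}
\end{equation}
for real $|b|\le1/8$ and $0<\rho\le1/8$. Indeed, by o-minimality there is $p$ such that $F$ is constant or at most $p$-valent on each complex line. Put $\mu=\max_{|\alpha|\le p}|\partial^\alpha F(b)|$. Cartwright's bound for a $p$-valent function in terms of its first $p+1$ coefficients \cite[Chapter 2]{Hay} gives $|F|\le C\mu$ on $|Z-b|\le7/16$. On the real cube, the Taylor polynomial of degree $p$ has supremum at least $c\rho^p\mu$, and the remainder is at most $C\rho^{p+1}\mu$. This proves \eqref{eq:double} for small $\rho$, hence for all $\rho$.

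\begin{lemma}\label{lem:reg}
Suppose the gap is $r$-generic, and let $F:K^r\to K$ be definable.
\begin{enumerate}
\item On some box, either $F=0$ or $1/2\le F/c\le2$ for some $c\in K^\times$.
\item In some frame, $F$ extends holomorphically to $\{|Z|<1\}$ for all large $t$. The extensions belong to one $\Ran$-definable family.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(x_0,\dots,x_{r-1})$ realize the type given by the boxes, and put $K_j=K\langle x_0,\dots,x_{j-1}\rangle$. The fibre of a box over $(x_0,\dots,x_{j-1})$ is an interval with centre $c_j\in K_j$. By \eqref{eq:refine}, $x_j-c_j$ is infinitesimal relative to its radius. The graph of a definable function contains no box, so it misses one. Hence each $g\in K_j$ lies outside one of these intervals, and then $x_j-g\sim c_j-g$. By Fact~\ref{fact:val}, every element of $K_r$ is $\asymp$ an element of $K$. As $K\supset\R$, this gives (1).

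(2) On some box $F$ is a term, and we use induction on terms. Sums and products are clear. Suppose a term $G$ has an extension and does not vanish identically. By (1) and \eqref{eq:double}, after a refinement $G/c$ is bounded on $|Z|\le1/4$. After another, \eqref{eq:refine} and Cauchy's estimates give $G/G(0)\to1$ uniformly on the polydisc. So the inverse and the roots of $G$ extend.

Consider a restricted analytic function of such terms. On some box its arguments stay outside its cube of definition, where it is zero, or stay inside. In the second case their extensions stay within $o(1)$ of the cube, and the function is holomorphic there.
\end{proof}

\begin{lemma}\label{lem:omega}
Full fields are $\omega$-free.
\end{lemma}

\begin{proof}
Otherwise take $f$ and $M$ as in Fact~\ref{fact:adh}(b). If $f=\omega(z)$ with $z\in M$, then $K\langle z\rangle$ is a $T$-Hardy field in which $K$ is cofinal. So $z\in K$, contrary to $f>\omega(K)$.

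Thus $f=\sigma(\gamma)$ with $\gamma\in\Gamma(M)$ and $\gamma<\Gamma(K)$. The germ $z=\log\gamma$ realizes the integrability gap. By Lemma~\ref{lem:int}, for each $h\in K$ we have $z-h\sim k$ for some $k\succ1$ in $K$, so $z'-h'\sim k'$. By Fact~\ref{fact:val}, every element of $K\langle z'\rangle$ is $\asymp$ an element of $K$. This is not true of $\gamma$, so $(z',\gamma)$ determines a type. Since $\gamma'=\gamma z'$ and $2z''=f+z'^2-\gamma^2$, it generates a proper $T$-Hardy field extension. As $t^{-2}\prec\gamma\prec1$, the field $K$ is cofinal in it, a contradiction.
\end{proof}

\begin{proposition}\label{prop:generic}
Every immediate gap in a full field is generic.
\end{proposition}

\begin{proof}
Suppose the gap is $r$-generic but not $(r+1)$-generic. We shall find a $C^r$ germ $y$ such that $\mathbf y=(y,\dots,y^{(r-1)})$ lies eventually in every box and $y^{(r)}\in K\langle\mathbf y\rangle$. Then $K\langle\mathbf y\rangle$ is a proper $T$-Hardy field extension. By Lemma~\ref{lem:reg}(1), $K$ is cofinal in it, which contradicts fullness.

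There is a definable $F:K^r\to K$ whose graph meets every box in $K^{r+1}$. Otherwise, given a cell decomposition, some box would lie over one base cell and miss all graphs above it, and so lie in one cell.

Choose a frame $(a,\fm,\ell)$ as in Lemma~\ref{lem:reg}(2). After refining it with $\ell$ sufficiently slow, $\fm/\ell$ is also the second entry of a frame. By an affine change of $y$ and a change of the variable $t$, we may assume that the frame is $(0,1,t)$. Put
\[
\mathcal N=\{\fn\in K\mid 0<\fn\prec1,\ \hat z-a\prec\fn\text{ for some }a\in K\},
\]
so that $1/t\in\mathcal N$. Let $\Omega\in K$ be $t$ plus the supremum of $|F|$ on the real cube $|Z|\le1/8$. By \eqref{eq:double} and Cauchy's estimates, each partial derivative of $F$ is $O(\Omega)$ on this cube.

Since its graph meets every box, Lemma~\ref{lem:reg}(1) shows that $F=O(1)$ on the box of a refinement $(a,\fn,\ell)$ with $\fn\preceq1/t$. By \eqref{eq:refine}, this box contains a cube of radius $\succeq\fn^rt^{-r^2}$. Hence \eqref{eq:double} gives
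\begin{equation}\label{eq:Omega}
\Omega\preceq\fn^{-N_0}\quad\text{for some }\fn\in\mathcal N\text{ and some }N_0.
\end{equation}
Let $M\supset K$ be an ordinary maximal Hardy field.

\medskip\noindent\emph{Case 1: $\fn^2\notin\mathcal N$ for some $\fn\in\mathcal N$.}
Decreasing $\fn$, we may assume \eqref{eq:Omega} and $\fn\preceq1/t$. Take a frame $(a,\fn,t)$. A Taylor polynomial $F_0$ of $F$ at the centre of its box, of high enough degree, satisfies $F-F_0\prec\fn^{2r+2}$ on that box. In any further refinement, the fibres of the box in the direction $y^{(r)}$ have radius $\succ\fn^2t^{-2r}\succeq\fn^{2r+2}$. So the graph of $F_0$ meets the double of each such box. By \eqref{eq:refine} it meets every box.

In the coordinates of any frame, $P=Y^{(r)}-F_0$ therefore has a zero with $|Z|\le1$, so its constant term is not strictly dominant. Lemma~\ref{lem:omega} and Fact~\ref{fact:adh}(c) give $y\in M$ realizing the gap. Its jets lie in all boxes. By $r$-genericity the entries of $\mathbf y$ are algebraically independent over $K$. So $y^{(r)}$ is algebraic over $K(\mathbf y)$ and lies in $K\langle\mathbf y\rangle$.

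\medskip\noindent\emph{Case 2: $\mathcal N$ is closed under products.}
By \eqref{eq:Omega}, all negative powers of $\Omega$ lie in $\mathcal N$. For $\fn\in\mathcal N$, call $a\in K$ \emph{$\fn$-close} if $\hat z-a\prec\fn^2$. If $a$ and $\tilde a$ are $\fn$-close, then \eqref{eq:refine} for the frame $(a,\fn^2,t)$ gives
\begin{equation}\label{eq:close}
a^{(r)}-F(\mathbf a)\preceq\Omega\fn,\qquad \mathbf a-\tilde{\mathbf a}\preceq\fn .
\end{equation}
Let $a_0$ be $\Omega^{-N}$-close, where $N$ is large in terms of $r$. By Fact~\ref{fact:adh}(a), with $\partial=d/dt$,
\[
L:=\partial^r-\sum_{j<r}\frac{\partial F}{\partial Z_j}(\mathbf a_0)\,\partial^j=(\partial-\lambda_r)\cdots(\partial-\lambda_1),\qquad\lambda_j\in M[i].
\]
We claim that $\kappa=\max|\lambda_j|$ is $O(\Omega)$. Suppose $\kappa\succ\Omega$. Then $g\preceq\kappa^k$ implies $g'\prec\kappa^{k+1}$. So the coefficient of $\partial^{r-k}$ differs by $o(\kappa^k)$ from the $k$-th elementary symmetric function of the $-\lambda_j$. All elementary symmetric functions of the $\lambda_j/\kappa$ then tend to $0$, which is absurd. The same estimate now gives $\lambda_j^{(k)}\preceq\Omega^{k+1}$.

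For $y=a_0+\zeta$, the equation $y^{(r)}=F(\mathbf y)$ reads $L\zeta=E(\boldsymbol\zeta)$, where
\[
E(x)=F(\mathbf a_0+x)-DF(\mathbf a_0)x-a_0^{(r)}.
\]
Let $\pi$ be the coordinatewise nearest point retraction of $\mathbb C^r$ onto the real cube $|x|\le\Omega^{1-N}$. The Lipschitz constant of $E\circ\pi$ is $O(\Omega^{2-N})$. Put
\[
u_j=t^{2j-2}(\partial-\lambda_{j-1})\cdots(\partial-\lambda_1)\zeta,\qquad 1\le j\le r.
\]
Then $u=Q\boldsymbol\zeta$ with $Q^{\pm1}\preceq\Omega^C$, where $C\ge2r+1$ depends only on $r$. The equation $L\zeta=E(\pi\boldsymbol\zeta)$ becomes
\begin{equation}\label{eq:sys}
u'=\operatorname{diag}(\mu_j)u+S(t,u),
\end{equation}
where $\mu_j=\lambda_j+(2j-2)/t$ and $S=(t^{-2}u_2,\dots,t^{-2}u_r,\,t^{2r-2}E(\pi Q^{-1}u))$. For large $N$, the map $S$ is $t^{-2}$-Lipschitz in $u$.

Let $\fn\in\mathcal N$ be small, let $a$ be $\fn$-close, and put $\fw=\Omega^C\fn\in\mathcal N$ and $u_a=Q(\mathbf a-\mathbf a_0)$. By \eqref{eq:close}, in terms of $v=u-u_a$ the system is
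\[
v'=\operatorname{diag}(\mu_j)v+\Phi_a(v),
\]
where $\Phi_a$ is $t^{-2}$-Lipschitz and $\Phi_a(0)=O(t^{-2}\fw)$.

Let $e_j=\exp\int\operatorname{Re}\mu_j\in M$. Call $j$ \emph{stable} if $e_j$ is $\prec$ every element of $\mathcal N$. For all sufficiently small $\fn$, the ratio $e_j/\fw$ decreases to $0$ if $j$ is stable, and increases to $\infty$ otherwise. Define
\[
(Ig)_j(t)=\int_{\tau_j}^t\exp\Big(\int_s^t\mu_j\Big)g_j(s)\,ds,
\]
with $\tau_j=\tau$ for stable $j$ and $\tau_j=\infty$ otherwise. For large $\tau$, the bound $|g|\le t^{-2}\fw$ on $[\tau,\infty)$ implies $|Ig|\le\fw/\tau$. So $I\Phi_a$ is a contraction on the space of continuous functions with finite norm $\sup|v|/\fw$. For one sufficiently small $\fn_1$, with corresponding $a_1$ and $\fw_1$, we obtain a solution $u=u_{a_1}+O(\fw_1)$ of \eqref{eq:sys}.

This same solution works for every $\fn\prec\fn_1$ in $\mathcal N$. Indeed $v=u-u_a$ is $O(\fw_1)$ by \eqref{eq:close}. Increase $\tau$ as needed. The function $v_0=v-I\Phi_a(v)$ solves the diagonal system and is $O(\fw_1)$. Only its stable components can be nonzero, so $v_0=O(\fw)$. The map $v_0+I\Phi_a(\cdot)$ is a contraction for both weights $\fw_1$ and $\fw$. Uniqueness of its fixed point gives $v=O(\fw)$.

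Thus $\boldsymbol\zeta=\mathbf a-\mathbf a_0+O(\Omega^{2C}\fn)$ for all small $\fn\in\mathcal N$ and all $\fn$-close $a$. In particular $\pi\boldsymbol\zeta=\operatorname{Re}\boldsymbol\zeta$ eventually. Since $L$ is real, $y=a_0+\operatorname{Re}\zeta$ solves $y^{(r)}=F(\mathbf y)$. For each refinement, the matrix $\Lambda^{-1}$ in \eqref{eq:refine} is bounded by the inverse of an element of $\mathcal N$. Hence $\mathbf y$ lies eventually in every box.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:env}}
For a $T$-Hardy field $K\supset H$, let $B$ be the set of $g\in K$ with $g>\eta$ eventually, and let $A=K\setminus B$. If some $g\in A$ satisfies $g\ge\eta$ eventually, we are done. We assume that this never happens.

\medskip\noindent\emph{Step 1: choice of $K$.}
We find a Liouville closed $K\supset\R$ in which $(A,B)$ is a gap, such that either $K$ is full or this gap is immediate and generic.

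Start with a full $K_0\supset H$ of countable cofinality. If $(A,B)$ is not a gap in $K_i$, then one side is empty or there is an endpoint $f_i$. By Fact~\ref{fact:growth}(b), choose $g>K_i$ so large that
\begin{itemize}
\item $g\in B$ if $B$ was empty, and $-g\in A$ if $A$ was empty;
\item $f_i-1/g\in B$ if $f_i=\min B$, and $f_i+1/g\in A$ if $f_i=\max A$.
\end{itemize}
Upper semicontinuity makes the choices in $B$ possible. By Lemmas~\ref{lem:large} and~\ref{lem:full}, $g$ lies in a full $K_{i+1}\supset K_i$ of countable cofinality.

Suppose this never stops, and put $K=\bigcup K_i$. For $i\ge1$ we have $f_{i+1}\ne f_i$, so $(A,B)$ is a gap in $K$. Both $\hat z-f_i$ and $f_{i+1}-f_i$ are $\prec$ every nonzero element of $K_i$, so the gap is immediate. Let $X$ be definable over $K_i$. By Lemma~\ref{lem:large} applied to $1/|f_{i+1}-f_i|$, the jet of $f_{i+1}$ is not on the boundary of $X$. So $X$ contains or misses the box of $(f_{i+1},\fm,t)$ for small $\fm\in K_{i+1}$. The gap is therefore generic.

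\medskip\noindent\emph{Step 2: a sequence of gaps.}
If the gap is an edge with data $f,\eps,V$, we make the increasing substitution $y=f+\eps e^{\eps\tilde y}$. We add $f$ to $H$ and transform $\eta$ accordingly, using the value $-\infty$ where $\eps=1$ and $\eta\le f$. The new gap is invariant under adding real numbers. So we may assume that our gap $(A_1,B_1)$ is immediate or has this invariance.

Suppose $(A_n,B_n)$ is an invariant edge with data $f_n,\eps_n,V_n$. Relate two unknowns $z_n,z_{n+1}$ by
\begin{equation}\label{eq:cascade}
w_n=\eps_n(z_n-f_n),\qquad w_n'=e^{\eps_nz_{n+1}}.
\end{equation}
Then $z_n'$ is an increasing function of $z_{n+1}$. Put $z_{n+1}\in K$ in $A_{n+1}$ or $B_{n+1}$ according as $z_n$ lies in $A_n$ or $B_n$. This does not depend on the constant of integration, and it defines another invariant gap. There are two cases.

\smallskip\noindent\emph{Case I.} We reach an immediate gap $(A_k,B_k)$. It is generic, by Step 1 or Proposition~\ref{prop:generic}.

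\smallskip\noindent\emph{Case II.} All the gaps are edges. Then each $V_n$ contains some $h_n\to+\infty$, since otherwise the next gap would be the integrability gap up to sign. We arrange $h_{n+1}'\le h_n'$.

\smallskip
Enlarge $H$ to a countable $T$-Hardy subfield of $K$ that is closed under $\exp$ and $\log$ and contains all $f_n,h_n$.

\medskip\noindent\emph{Step 3: conditions on $y=z_1$.}
For each $m\ge1$ we define a finite list $C_m$ of conditions, increasing with $m$. We also define an index $k_m$, a germ $\ell_m$, and a convex set $I_m\subset K$ meeting both sides of the gap with index $k_m$.

In Case I, choose successively refining frames $(a_m,\fm_m,\ell_m)$ such that each $H$-definable set contains or misses one of their boxes. The list $C_m$ says that $z_k$ is $C^m$ and that its $m$-jet lies in the first $m$ boxes. Put $k_m=k$ and $I_m=\{g\mid g-a_m\prec\fm_m\}$. If each $C_m$ holds eventually, then $z_k$ and its derivatives determine a type over $H$. By \eqref{eq:cascade}, $y$ then lies in a $T$-Hardy field containing $H$.

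In Case II, consider the countably many inequalities
\begin{equation}\label{eq:ineq}
z_n>g\quad(g\in A_n\cap H),\qquad z_n<g\quad(g\in B_n\cap H).
\end{equation}
Define $q_n\in H$ by $\log(w_n'/h_n')=\eps_n\eps_{n+1}(w_{n+1}-q_n)$. Let $C_m$ contain finitely many inequalities \eqref{eq:ineq} with $n\le m$, so that each occurs in some $C_m$. We include enough of them to imply $w_n>h_n$ for $n\le m$, and
\begin{equation}\label{eq:aux}
w_n'>h_n',\qquad w_{n+1}+|q_n|\le3|w_{n+1}-q_n|\qquad(n<m).
\end{equation}
For the last inequality, require $w_{n+1}>2|q_n|$ if $q_n\in V_{n+1}$, and $w_{n+1}<|q_n|/2$ otherwise. We also include in $C_m$ the conditions
\begin{equation}\label{eq:star}
w_n'\le h_n'w_n^2\qquad(n\le m).
\end{equation}
Together, \eqref{eq:aux} and \eqref{eq:star} give
\begin{equation}\label{eq:log}
w_{n+1}+|q_n|\le6\log w_n .
\end{equation}
If each $C_m$ holds eventually, then $w_{n+1}=o(w_n)$, and $w_n/|g|$ tends to $0$ or $\infty$ for every $g\in H^\times$. So the germs $e^{w_n}$ are independent over $H$. By \eqref{eq:cascade} their derivatives are monomials in them over $H$. Again $y$ lies in a $T$-Hardy field containing $H$.

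In Case II put $k_m=m+1$ and $\ell_m=t$. Choose $I_m$ so that, for $z_{m+1}\in I_m$, all solutions of \eqref{eq:cascade} eventually satisfy $w_m'>h_m'$ and the inequalities \eqref{eq:ineq} in $C_m$. This can be done one index at a time. Indeed, let $u_1\in V_n$ tend to $+\infty$ and let $u_2>V_n$. The condition $2u_1'\le w_n'\le u_2'/2$ defines an interval around the next gap, and it implies $u_1<w_n<u_2$.

\medskip\noindent\emph{Step 4: steering.}
At stage $m$ we have a function $y\ge\eta$ on a fixed half-line. Its germ is the first entry of a solution $z_1,\dots,z_{k_m}\in K$ of \eqref{eq:cascade}, with $z:=z_{k_m}\in I_m\cap B_{k_m}$. At stage $1$ any such solution will do.

Choose $\alpha\in I_m\cap A_{k_m}$. Choose $\beta<z$ in $B_{k_m}$ suitable for the next stage. In Case I this means $\beta\in I_{m+1}$. In Case II it means that $\beta$ is obtained by \eqref{eq:cascade} from an element of $I_{m+1}$.

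Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty]$. For large $\tau$ and $0\le s\le\infty$, put $\theta=\ell_m(t)-\ell_m(\tau)$ and
\[
c_{\tau,s}=z-\chi(\theta)\big[(z-\beta)+(\beta-\alpha)\chi(s-\theta)\big].
\]
This function is nonincreasing in $s$, and for $s=0$ and $s=\infty$ it is nondecreasing in $\tau$. It is eventually $\beta$ if $s<\infty$, and eventually $\alpha$ if $s=\infty$.

Define $y_{\tau,s}$ by keeping all $z_n$ up to time $\tau$, and then solving \eqref{eq:cascade} with $c_{\tau,s}$ in place of $z$. In Case II we replace the top equation by
\begin{equation}\label{eq:min}
w_m'=\min\big(e^{\eps_mc_{\tau,s}},\,h_m'w_m^2\big).
\end{equation}
The original germs satisfy \eqref{eq:star} strictly, by \eqref{eq:H}, so they solve the modified system with $z$ in place of $c_{\tau,s}$. The solutions exist for all $t\ge\tau$, and each $z_n$ depends continuously and monotonically on $c_{\tau,s}$.

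The minimum in \eqref{eq:min} is eventually its first entry. To see this, write that entry for large $t$ as $h_m'u^2$, with $u\ge1$ in $K$. If $w_m\le u$ on a half-line, then $(1/w_m)'=-h_m'$ there, which is impossible. At a late time with $w_m=u$ we have $w_m'=h_m'u^2>u'$, by \eqref{eq:H}. So $w_m>u$ eventually. In both cases, then, the germ of $y_{\tau,s}$ lies in $B_1$ for $s<\infty$ and in $A_1$ for $s=\infty$.

We claim that for large $\tau$ the list $C_m$ holds on $[\tau,\infty)$, for all $s$. In Case I, the coordinates $Z_j$ of $c_{\tau,s}$ in the $m$-th frame are combinations of finitely many fixed infinitesimal germs, with uniformly bounded coefficients. This proves the claim there.

In Case II fix a large $\tau_0$. For $\tau\ge\tau_0$, each modified $z_n$ lies between the original one and the one for $(\tau_0,\infty)$. Both bounds eventually satisfy the required inequalities \eqref{eq:ineq}. Condition \eqref{eq:star} holds for $n=m$ by \eqref{eq:min}, and we prove it for $n<m$ by downward induction. The function $\Delta=2\log w_n-\log(w_n'/h_n')$ is positive at $\tau$. Applying \eqref{eq:H} to $\arctan q_n$ gives $|q_n'|\le h_n'(1+q_n^2)$. At a zero of $\Delta$, inequality \eqref{eq:log} holds, and so
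\[
\Delta'\ge h_n'\big(2w_n-w_{n+1}^2-1-q_n^2\big)\ge h_n'\big(2w_n-1-36\log^2w_n\big)>0,
\]
because $w_n>h_n$ is large. Thus $\Delta$ stays positive, and the claim follows.

\medskip\noindent\emph{Step 5: contact.}
In either case fix a large $\tau_0$. For $\tau\ge\tau_0$ we have $y_{\tau,0}\ge y_{\tau_0,0}$, and the latter germ lies in $B_1$. Fix $\tau$ so large that the claim holds and $y_{\tau,0}>\eta$ on $[\tau,\infty)$.

Since $y_{\tau,\infty}\in A_1$, there is a finite $s_1$ such that $y_{\tau,s_1}\le\eta$ at some $t\ge\tau$. Consider
\[
\{(s,t)\mid 0\le s\le s_1,\ t\ge\tau,\ y_{\tau,s}(t)\le\eta(t)\}.
\]
This set is closed by upper semicontinuity. It is bounded because $y_{\tau,s}\ge y_{\tau,s_1}>\eta$ for large $t$. Let $s^*$ be the least $s$ that occurs in it. Then $s^*>0$, and by continuity $y_{\tau,s^*}\ge\eta$, with equality at some $t\ge\tau$.

We use $y_{\tau,s^*}$ as the input of stage $m+1$, with the next $\tau$ beyond this contact and beyond $m$. The functions stabilize on compact intervals. Their limit majorizes $\eta$, touches it at arbitrarily large times, and eventually satisfies each $C_m$. By Step 3, the theorem follows. \qed

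\subsection{The structure}
A \emph{Hardy curve} is a tuple of germs from one $T$-Hardy field. Let $\G_\LL$ consist of the sets $X\subset\R^n$, $n\ge1$, such that every Hardy curve in $\R^n$ is eventually inside or eventually outside $X$.

\begin{proposition}\label{prop:structure}
$\G_\LL$ is an exponentially bounded o-minimal structure. It defines $\exp$ and all sets definable in $\LL$ with real parameters. Every maximal $T$-Hardy field is closed under its functions.
\end{proposition}

\begin{proof}
Closure under Boolean operations and products is clear. The stated sets belong to $\G_\LL$ because real numbers and exponentials can be adjoined to any $T$-Hardy field.

Let $X\subset\R^{n+1}$ belong to $\G_\LL$, and let $q$ be a Hardy curve with $(q(t_i),y_i)\in X$ for some $t_i\to\infty$. The curve $q$ lies in a countable $T$-Hardy field. Theorem~\ref{thm:env} gives a Hardy curve $(q,y)$ with $y(t_i)=y_i$ for infinitely many $i$. This curve is eventually in $X$, so $q$ is eventually in the projection of $X$. Hence $\G_\LL$ is closed under projection.

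For $X\subset\R$, the curves $a\pm1/t$ and $\pm t$ show that the boundary of $X$ has no accumulation point in $[-\infty,\infty]$. This is o-minimality.

Let $\HH$ be a maximal $T$-Hardy field, let $q\in\HH^n$, and let $\phi$ be definable. Take any countable $T$-Hardy subfield $H$ containing $q$. By Theorem~\ref{thm:env}, some $y$ in an extension of $H$ agrees with $\phi(q)$ at arbitrarily large times, hence eventually. So $\phi(q)$ and its derivatives determine a type over every such $H$, hence over $\HH$. By maximality $\phi(q)\in\HH$.

Finally, suppose a definable germ $y$ exceeds every $\exp_N$. It lies in every maximal $T$-Hardy field. Its iterated logarithmic derivatives $y_n$ also exceed every $\exp_N$, and they are independent over $\R$ as in Lemma~\ref{lem:large}. Let $\tilde y_n$ be those of $y+\sin t$. The identity
\[
\tilde y_{n+1}-y_{n+1}=\big(\log(1+(\tilde y_n-y_n)/y_n)\big)'
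\]
shows inductively that $\tilde y_n-y_n$ and all its derivatives are bounded. So the $\tilde y_n$ are independent as well, and $y+\sin t$ lies in a maximal $T$-Hardy field. That field contains $\sin t$, which is absurd.
\end{proof}

The structures $\G_\LL$ increase with $\LL$, and the admissible languages form a directed family. We put $\G=\bigcup_\LL\G_\LL$. This is an exponentially bounded o-minimal expansion of $\R_{\mathrm{an},\exp}$.

\subsection{Finite length for time-dependent gradients}
Fix a maximal $T$-Hardy field $\HH$. A set is \emph{$\HH$-definable} if, for large $t$, it has the form $\{(t,x)\mid(q(t),x)\in X\}$ with $X\in\G_\LL$ and $q\in\HH^p$. Definable choice and $C^1$ cell decomposition apply to such sets, because $q(t)$ stays eventually in one cell of any decomposition. Partial derivatives of $\HH$-definable functions are $\HH$-definable. By Proposition~\ref{prop:structure}, $\HH$-definable functions of $t$ alone belong to $\HH$. Norms are now Euclidean.

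In the next statement $c$ stands for the value of a potential, and $a,\xi$ for its derivatives in time and space.

\begin{proposition}\label{prop:length}
Let $Z$ be an $\HH$-definable set of tuples $(t,w,c,a,\xi)$ with $|w|\le1$, such that
\begin{equation}\label{eq:contact}
dc=a\,dt+\langle\xi,dw\rangle
\end{equation}
along every $C^1$ path in $Z$. Let $w(t),c(t)$ be locally absolutely continuous, and let $a(t),\xi(t)$ be measurable. Suppose that almost everywhere this tuple lies in $Z$, satisfies \eqref{eq:contact}, and obeys
\[
\langle\xi,\dot w\rangle\le-2\lambda|\xi|^2+h_0^2,
\]
where $\lambda>0$ is real and $h_0\in\HH^{>0}$ is integrable. Then $\int^\infty|\xi|\,dt<\infty$.
\end{proposition}

\begin{proof}
At a point of $Z$ with coordinates in $\HH$, \eqref{eq:contact} gives
\begin{equation}\label{eq:point}
a-\lambda|\xi|^2\le c'+|w'|^2/(4\lambda)\le c'+1 .
\end{equation}
By definable choice, $a-\lambda|\xi|^2$ is therefore bounded above on each fibre of $Z$ over $(t,c)$, for large $t$. Choose definably a point $(\bar w,\bar a,\bar\xi)$ in each nonempty fibre that maximizes it up to $h_0^2$. Along the given path,
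\begin{equation}\label{eq:cdot}
\dot c\le\bar a-\lambda|\bar\xi|^2-\lambda|\xi|^2+2h_0^2 .
\end{equation}
Decompose the projection of $Z$ to the $(t,c)$-plane into finitely many graphs and open bands. We do this so that on each band the selection is $C^1$ and each $\partial_c\bar w_i$ has constant sign. It suffices to bound $\int|\xi|$ over the times spent in each piece.

On the graph of $c_1\in\HH$ we have $\dot c=c_1'$ almost everywhere. Then \eqref{eq:point} and \eqref{eq:cdot} give $|\xi|=O(|\bar w'|+h_0)$, where $\bar w=\bar w(t,c_1(t))$. This bound is integrable.

On a band, \eqref{eq:contact} gives $\langle\bar\xi,\partial_c\bar w\rangle=1$. With suitable signs, the bounded function $\psi=\sum\pm\bar w_i$ satisfies
\[
\psi_c\ge|\partial_c\bar w|\ge1/|\bar\xi| .
\]
Put $v=-\psi_t/\psi_c$ and $D=\partial_t+v\partial_c$, so that $D\psi=0$.

Suppose $u$ is bounded, $C^1$ and $\HH$-definable on a sub-band, with $|u_c|\le\psi_c$. We claim that $\sup_c|Du|$ is integrable. For each $c_1\in\HH$ in the sub-band,
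\[
Du(t,c_1)=\frac{d}{dt}u(t,c_1)-\frac{u_c}{\psi_c}\,\frac{d}{dt}\psi(t,c_1).
\]
This is integrable, since $u(t,c_1)$ and $\psi(t,c_1)$ are bounded elements of $\HH$. Choosing $c_1$ definably with $|Du(t,c_1)|\ge\min(1,\frac12\sup_c|Du|)$ proves the claim.

The claim applies to the coordinates of $\bar w$. Also $v=\bar a+\langle\bar\xi,D\bar w\rangle$, by \eqref{eq:contact}. So \eqref{eq:cdot} gives, for some integrable $h\in\HH^{>0}$,
\begin{equation}\label{eq:drift}
\dot c-v\le\tfrac\lambda4\big(h^2-2|\bar\xi|^2-4|\xi|^2\big).
\end{equation}
Subdivide so that on each band either $|\bar\xi|\ge h$ or $|\bar\xi|<h$. In the first case take $u=\psi$. In the second case $\psi_c>1/h$, so the band has width $O(h)$, and we take $u=(c-c^-)/h$, where $c^-$ is its lower boundary. The claim applies to $u$ in both cases.

The right side of \eqref{eq:drift} is at most $-\lambda|\bar\xi||\xi|$ in the first case, and at most $\lambda h(h-|\xi|)$ in the second. So while the path is in the band,
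\[
\frac{d}{dt}u(t,c(t))=Du+u_c(\dot c-v)\le k-\lambda|\xi|,
\]
with $k\ge0$ integrable.

It remains to allow repeated visits to the band. Let $u^-<u^+$ be the limits of $u$ at its two sides. They are bounded elements of $\HH$, and we increase $k$ to dominate their derivatives. Extend $u$ by $u^-$ below the band and by $u^+$ above it. The extension is continuous by Dini's theorem. On a compact time interval, truncate $u(t,c(t))$ to $[u^-+\delta,u^+-\delta]$, for small $\delta>0$. The result is absolutely continuous and uniformly bounded. Its derivative is at most $k$ almost everywhere, and at most $k-\lambda|\xi|$ where the truncation is inactive. Integrating and letting $\delta\to0$ gives a bound independent of the interval.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:an} and~\ref{thm:closed}}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Part (1) is in Proposition~\ref{prop:structure}. For (2), choose $\LL$ such that $f$ and $R$ are definable in $\G_\LL$. Let $(s,p)$ be a Hardy curve in $\R\times\R^n$ that meets the graph of $x$ at arbitrarily large times. Then $s\in J$ and $p\in U$ eventually. We must show that $d=x\circ s-p$ is eventually zero. This is clear if $s$ is constant, so assume $s'\ne0$.

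Suppose $d$ is not eventually zero. Apply Theorem~\ref{thm:env} to $|d|$. We obtain a maximal $T$-Hardy field $\HH$ containing $s,p$ and a germ $\rho>0$, such that $w=d/\rho$ satisfies $|w|\le1$ and $|w|$ takes both values $0$ and $1$ at arbitrarily large times. So $w$ has infinite length.

Put $W=R(p)^{-1}$ and
\[
F(t,w)=\frac{s'}{\rho^2}f(p+\rho w)+\frac1\rho\langle Wp',w\rangle+\frac{\rho'}{2\rho}\langle Ww,w\rangle .
\]
For $\zeta\in\partial f(p+\rho w)$, let $a$ and $\xi$ be the formal derivatives of $F$ in $t$ and $w$, with $\zeta$ in place of $\nabla f$. Thus
\[
\xi=\rho^{-1}\big(s'\zeta+W(p'+\rho'w)\big).
\]
The tuples $(t,w,F,a,\xi)$ with $|w|\le1$ and $p+\rho w\in U$ form an $\HH$-definable set $Z$. Along any absolutely continuous curve $\gamma$, at almost every time, $(f\circ\gamma)'=\langle\zeta,\gamma'\rangle$ for all $\zeta\in\partial f(\gamma)$ \cite[Theorem 5.8]{DDKL}. This gives \eqref{eq:contact}, both along $C^1$ paths in $Z$ and along our path.

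Take for $\zeta$ the subgradient with $\dot x=-R(x)\zeta$. Writing $R$ for $R(x\circ s)$, we find
\[
\dot w=-R\xi+e,\qquad e=\rho^{-1}(RW-1)(p'+\rho'w).
\]
If $R$ is the identity, then $e=0$. Otherwise $x(J)$ is relatively compact. Then $p$ converges to a point of $U$, and $\rho$ is bounded because it equals $|d|$ at arbitrarily large times. The matrices $R$ are bounded and uniformly positive definite, and $RW-1=O(\rho)$ by the Lipschitz condition. So $e=O(|p'|+|\rho'|)$, and this bound is an integrable element of $\HH$.

In both cases Proposition~\ref{prop:length} applies. It gives $\int^\infty|\dot w|<\infty$, a contradiction. Hence the graph of $x$ belongs to $\G_\LL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
Cover the closure of $x(J)$ by finitely many balls that are relatively compact in $U$. On their union, $f$ and the inverse $R$ of the metric are definable in $\Ran$. Apply Theorem~\ref{thm:closed}.
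\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:types} and~\ref{cor:loj}]
The first follows from triangulation and Hardt triviality in $\G$ \cite{vdD98}. For the second, assume $G\not\equiv0$. For large $s$, the function $m(s)=\min\{|F|\mid |G|\ge1/s\}$ is definable and positive. By Theorem~\ref{thm:closed}(1), $1/m(s)\le\exp_N(s)$ eventually. The constant $c$ covers the remaining compact set.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Relative position of trajectories}
Take finitely many trajectories as in Theorem~\ref{thm:an}, in the same space. By Corollary~\ref{cor:types}, the number of isolated crossings and self-crossings of their images under a linear map to the plane is bounded independently of the map. Their secant varieties, convex hulls and distance functions are definable, so they admit finite $C^r$ stratifications for every $r$.

Suppose two nonconstant trajectories of $f$ have the same limit, and parametrize both by the value of $f$. Near the limit, their difference is zero or has a direction that is a bounded definable curve. Such a curve has finite length. So two gradient trajectories cannot wind infinitely often around each other.

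\subsection{Comparison of descent methods}
Let $x_1,x_2$ be subgradient curves of locally Lipschitz objectives $f_1,f_2$ definable in $\R_{\mathrm{an},\exp}$. This includes the training losses of networks with ReLU or sigmoid activations, and the curves may be unbounded. Suppose $f_i\circ x_i$ is strictly decreasing, with inverse $t_i(c)$. For any definable measures of quality $g_1,g_2$, the function
\[
c\longmapsto g_1\big(x_1(t_1(c))\big)-g_2\big(x_2(t_2(c))\big)
\]
is definable. So the ranking of two runs at equal objective value changes only finitely often. Since Theorem~\ref{thm:closed} can be iterated, the same holds when an objective is defined using earlier runs.

\section{Conclusion}\label{sec:concl}

Relatively compact analytic gradient trajectories all lie in one o-minimal structure, in which a {\L}ojasiewicz inequality holds with iterated exponentials in place of powers. The proof treats finitely many trajectories at a time and gives no explicit bounds. It leaves three questions.

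Can the bounds in Corollary~\ref{cor:types} be made independent of the initial conditions and, for polynomial data, explicit in the degrees and dimensions, in the spirit of \cite{BM}? Is the whole flow of an analytic gradient on a compact manifold definable in some o-minimal structure? Does Theorem~\ref{thm:closed}(2) hold over an arbitrary o-minimal structure in place of $\Ran$? For a polynomially bounded structure, the main missing ingredient is a substitute for the holomorphic extensions in Lemma~\ref{lem:reg}.

\begin{thebibliography}{99}
\bibitem{ADH} M.~Aschenbrenner, L.~van den Dries, J.~van der Hoeven, \emph{Asymptotic Differential Algebra and Model Theory of Transseries}, Ann. of Math. Stud. 195, Princeton, 2017.
\bibitem{ADHom} M.~Aschenbrenner, L.~van den Dries, J.~van der Hoeven, \emph{Constructing $\omega$-free Hardy fields}, arXiv:2404.03695.
\bibitem{ADHgap} M.~Aschenbrenner, L.~van den Dries, J.~van der Hoeven, \emph{Filling gaps in Hardy fields}, arXiv:2308.02446.
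\bibitem{ADHmax} M.~Aschenbrenner, L.~van den Dries, J.~van der Hoeven, \emph{The theory of maximal Hardy fields}, arXiv:2408.05232.
\bibitem{BM} S.~Basu, A.~Mohammad-Nezhad, \emph{Improved effective {\L}ojasiewicz inequality and applications}, arXiv:2211.10034.
\bibitem{Bos} M.~Boshernitzan, \emph{Hardy fields and existence of transexponential functions}, Aequationes Math. 30 (1986).
\bibitem{DD} A.~Daniilidis, D.~Drusvyatskiy, \emph{Sweeping by a tame process}, Ann. Inst. Fourier 67 (2017).
\bibitem{DDKL} D.~Davis, D.~Drusvyatskiy, S.~Kakade, J.~D.~Lee, \emph{Stochastic subgradient method converges on tame functions}, Found. Comput. Math. 20 (2020).
\bibitem{DJK} T.~Do, A.~Jentzen, B.~Kuckuck, \emph{On the gradient conjecture at infinity: Finite spherical length for gradient trajectories of definable potentials}, arXiv:2610.29211.
\bibitem{vdD97} L.~van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic 62 (1997).
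\bibitem{vdD98} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge, 1998.
\bibitem{DMM} L.~van den Dries, A.~Macintyre, D.~Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. 140 (1994).
\bibitem{DS} L.~van den Dries, P.~Speissegger, \emph{The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. 81 (2000).
\bibitem{Hay} W.~K.~Hayman, \emph{Multivalent Functions}, 2nd ed., Cambridge, 1994.
\bibitem{vdH} J.~van der Hoeven, \emph{Transserial Hardy fields}, Ast\'erisque 323 (2009).
\bibitem{Kur} K.~Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).
\bibitem{KMP} K.~Kurdyka, T.~Mostowski, A.~Parusi\'nski, \emph{Proof of the gradient conjecture of R.~Thom}, Ann. of Math. 152 (2000).
\bibitem{LSS} O.~Le Gal, F.~Sanz, P.~Speissegger, \emph{Trajectories in interlaced integral pencils of 3-dimensional analytic vector fields are o-minimal}, arXiv:1310.2225.
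\bibitem{Loj} S.~{\L}ojasiewicz, \emph{Sur les trajectoires du gradient d'une fonction analytique}, Seminari di Geometria, Bologna (1983), 115--117.
\bibitem{NO1} \emph{Non-oscillation of real analytic gradient trajectories}, preprint, arXiv:2612.21513.
\bibitem{NO2} \emph{Non-oscillation of gradient trajectories for definable potentials}, preprint, arXiv:2612.33902.
\bibitem{RSS} J.-P.~Rolin, F.~Sanz, R.~Sch\"afke, \emph{Quasi-analytic solutions of analytic ordinary differential equations and o-minimal structures}, Proc. London Math. Soc. 95 (2007).
\bibitem{Spe} P.~Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. 508 (1999).
\end{thebibliography}

\end{document}
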